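\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\p{\partial}
\def\vphi{\varphi}
\def\eps{\varepsilon}
\def\cH{{\mathcal H}}
\def\cE{{\mathcal E}}
\def\cX{{\mathcal X}}
\def\cQ{{\mathcal Q}}
\def\tr{\mathrm{tr}}
\def\Id{\mathrm{Id}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newtheorem{claim}[prop]{Claim}

\begin{document}
\title{On the partial regularity of the Calabi flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

In \cite{Ca}, E. Calabi proposed to search for a canonical metric in a K\"ahler class $[\omega]$ by means of the fourth order parabolic equation
\begin{equation}\label{flow}
\frac{\p\vphi}{\p t}=R_\vphi-\underline R .
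\end{equation}
On a Riemann surface this flow exists for all time and converges \cite{Chr}, \cite{Ch01}. In higher dimensions, X. X. Chen and W. Y. He \cite{CH} established short time existence, stability near a constant scalar curvature metric, and extension under a bound on the Ricci curvature. They expected the flow to exist globally, and any singularities of its limit to lie in a small set. Their Ricci bound was weakened to a bound on the scalar curvature by Chen-Cheng \cite{CC}, and to an $L^p$ bound on it, $p>n$, by Li-Zhang-Zheng \cite{LZZ}. On surfaces, Li-Wang-Zheng \cite{LWZ} showed that a bound on the Sobolev constant suffices. Some hypothesis is needed in general: the recent preprint \cite{OA} constructs a finite time singularity on $\mathbb{CP}^{10}$.

The problem is therefore to continue the flow through its singularities. There is a canonical candidate. J. Streets \cite{St} constructed a global weak solution by minimizing movements for the K-energy, and showed that it agrees with the smooth flow while the latter exists. Berman-Darvas-Lu \cite{BDL} realized it as a curve of potentials of finite energy and finite entropy. Smoothing results are known for initial metrics which are close in $L^\infty$ to smooth ones \cite{HZ}, and for invariant metrics on two dimensional tori \cite{Hu}. For large data on a general manifold, these works do not show that the weak flow is a K\"ahler metric near even one point at the first singular time. Our main result is the following.

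\begin{theo}\label{main} (Partial regularity theorem)
Let $(M,\omega)$ be a compact K\"ahler manifold of any dimension $n$, and let $\vphi(t)$, $0\le t<\infty$, be the weak Calabi flow starting from any smooth K\"ahler potential. There is a closed set $\Sigma\subset M\times(0,\infty)$ of measure zero, outside of which $\vphi$ is smooth, $\omega_\vphi>0$, and (\ref{flow}) holds. Moreover, for every $t>0$ the slice $\Sigma_t$ carries no volume:
\[
\int_{M\setminus\Sigma_t}\omega_{\vphi(t)}^n=\int_M\omega^n .
\]
\end{theo}

Since no time is excluded, this gives information about classical solutions.

\begin{cor}
If a smooth Calabi flow becomes singular at a finite time, then the metrics converge smoothly, on compact subsets of an open set $U\subset M$, to a K\"ahler metric on $U$ whose volume is that of $M$.
\end{cor}

\begin{rem}
By \cite{OA}, $\Sigma$ can be nonempty. Theorem \ref{main} is of the same type as the theorems of Caffarelli-Kohn-Nirenberg \cite{CKN} and Chen-Struwe \cite{CS}, but we do not bound the Hausdorff dimension of $\Sigma$.
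\end{rem}

The first half of the proof consists of estimates which need no assumption on curvature or Sobolev constants.

\begin{theo}\label{apriori} (A priori estimates)
Write $\omega_{\vphi(t)}^n=e^{F(t)}\omega^n$, and let $p<\frac{n+2}{n+1}$ and $b<\frac12$. For some $\gamma>0$, on every bounded time interval,
\[
\|e^{F(t)}\|_{L^p}+\|\vphi(t)\|_{C^\gamma}\le C,\quad |\vphi(t)-\vphi(t')|\le C|t-t'|^b,\quad \iint e^{-F/n}\,\omega^n dt\le C .
\]
\end{theo}

They come from a monotonicity formula for $\int e^{\alpha F-\Lambda\vphi}\omega_\vphi^n$, $0<\alpha<\frac1{n+1}$, which is a Bochner formula for second derivatives of local holomorphic functions. It plays the role of the entropy estimates for thin film equations \cite{BF}. We transfer it to the weak flow by geodesic convexity, in the spirit of \cite{MMS}.

The second half is an $\eps$-regularity theorem, Theorem \ref{epsreg}, proved by the blow-up method (cf. \cite{Ev}). The difficulty is that no upper or lower bound on the metric is available, so the equation is not uniformly parabolic. We control the degenerate region by a Hardy inequality, built from an auxiliary Monge-Amp\`ere equation. The use of such auxiliary equations goes back to \cite{CC}.

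\section{Preliminary}
\subsection{Notations}

We assume that $M$ is connected and $n\ge2$. Let $\cH$ be the space of smooth K\"ahler potentials, and $\cH'$ the space of $\vphi\in\bigcap_pW^{4,p}$ with $\omega_\vphi=\omega+\sqrt{-1}\p\bar\p\vphi>0$. Integral formulas involving at most four derivatives extend from $\cH$ to $\cH'$ by density. Put
\[
dV=\frac{\omega^n}{\int\omega^n},\qquad dv=dv_\vphi=e^FdV=\frac{\omega_\vphi^n}{\int\omega^n},\qquad T=\tr_\vphi\omega,\qquad s=R-\underline R .
\]
Curvatures, covariant derivatives and norms refer to $\omega_\vphi$. A subscript $0$ on $\nabla$ or $\triangle$ refers to the background or Euclidean metric. We write $\triangle u=g_\vphi^{i\bar j}u_{i\bar j}$ and $\nabla u\cdot\nabla u'=\mathrm{Re}\,g_\vphi^{i\bar j}u_iu'_{\bar j}$. The Hessian of type $(2,0)$ is $\nabla\nabla u$, and $\|\cdot\|$ is the norm of $L^2(dv)$. Thus
\[
\triangle\vphi=n-T,\qquad \triangle F=-R+\tr_\vphi Ric(\omega).
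\]
A local potential of $\omega$ is denoted by $\rho$. For a closed $(1,1)$ form $\chi$, the functionals $I$, $J_\chi$ and the K-energy $K$ vanish at $0$ and have gradients $1$, $\tr_\vphi\chi-\underline\chi$ and $-s$ in $L^2(dv)$, where $\underline\chi$ is the average of $\tr_\vphi\chi$. One has
\[
K=\int F\,dv+J_{-Ric(\omega)},\qquad J_\omega=I-\int\vphi\,dv\ge0 .
\]

\subsection{Elliptic estimates}

We use the following known results.

\smallskip\noindent
{\bf (A)} \cite{Ko} If $\vphi$ has finite energy and $\|e^F\|_{L^p}\le C$ with $p>1$, then $\vphi-\sup\vphi$ is bounded in $C^\gamma$ for some $\gamma\in(0,1)$. If also $\psi$ is $\omega$-plurisubharmonic and $|\vphi|,|\psi|\le C$, then
\begin{equation}\label{stab}
\sup(\psi-\vphi)\le C\,v_\vphi(\{\vphi<\psi\})^{1/2n}.
\end{equation}
This form of the stability estimate results from iterating the usual capacity inequality $y(c+C\eps)\le C\eps^{-2n}y(c)^2$, where $y(c)=v_\vphi(\{\vphi<\psi-c\})$.

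\smallskip\noindent
{\bf (B)} \cite{Ko}, \cite{CKNS} On a ball, the equation $\det\psi_{i\bar j}=f\geq 0$ with zero boundary values has a continuous plurisubharmonic solution with $|\psi|\le C\|f\|_{L^p}^{1/n}$, for $p>1$. It is smooth if $f$ is smooth and positive on the closed ball.

\smallskip\noindent
{\bf (C)} \cite{CH2} If $F\in W^{1,p}$, $p>2n$, and $\int e^FdV=1$, then $dv_\vphi=e^FdV$ has a solution $\vphi\in W^{3,p}$, with bounds depending on $\|F\|_{W^{1,p}}$.

\smallskip\noindent
{\bf (D)} \cite{CC}, see also \cite[Theorem 1.1]{LZZ}. Let $\vphi\in\cH$ solve $\triangle F=-f+\tr_\vphi\chi$. If $\int F\,dv$, $\sup|f|$ and $\sup|\chi|_\omega$ are bounded, then $\omega_\vphi$ is uniformly equivalent to $\omega$, and $F$ is bounded in every $W^{2,p}$.

\smallskip
Statement (D) also holds for $\vphi\in\cH'$ and $f\in L^\infty$. Indeed, let $f_j\to f$ in $L^p$ be smooth and uniformly bounded. The linearized operator $W^{4,p}\to L^p$ is Fredholm. So, after adding to $f_j$ a small element of a fixed finite dimensional space of smooth functions, the implicit function theorem gives smooth solutions $\vphi_j\to\vphi$.

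\subsection{The weak Calabi flow}

We recall facts from \cite{Ch00}, \cite{CaCh}, \cite{Da}, \cite{BDL}. The completion of $\cH$ in the Mabuchi distance $d$ is the finite energy space $\cE^2$. It is a CAT(0) space, and
\begin{equation}\label{dist}
C^{-1}d(u,u')^2\le\int(u-u')^2(dv_u+dv_{u'})\le C\,d(u,u')^2 .
\end{equation}
If $u''\le u'\le u$, then $d(u,u')$ and $d(u',u'')$ are at most $d(u,u'')$. Also $|J_\chi(u)|\le Cd(0,u)$. The K-energy extends to a convex lower semicontinuous function on $\cE^2$, and every $u$ is a limit of $u_j\in\cH$ with $K(u_j)\to K(u)$.

If $u,u'$ have bounded Laplacian, so does the largest potential $U\le\min(u,u')$. It is the point nearest to $u$ in the closed convex set of potentials below $u'$, and
\begin{equation}\label{env}
dv_U=1_{\{U=u\}}dv_u+1_{\{U=u'<u\}}dv_{u'} .
\end{equation}

For $\vphi,u$ with bounded Laplacian, let $\xi(u)=\xi_\vphi(u)$ be the initial velocity of the geodesic from $\vphi$ to $u$, parametrized by $[0,1]$. Then
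\begin{equation}\label{xi}
\inf(u-\vphi)\le\xi(u)\le u-\vphi,\quad \|\xi(u)\|=d(\vphi,u),\quad\int\xi(u)\,dv=I(u)-I(\vphi).
\end{equation}
If $\vphi_j\to\vphi$ in $C^2$, $\omega_\vphi>0$, and $u_j\to u$ uniformly, then $\xi_j\to\xi$ in every $L^p$. In fact $\limsup\xi_j\le\xi$, because the geodesics converge uniformly and are pointwise convex in time, and the integrals converge by (\ref{xi}).

For $\vphi\in\cH'$, $\chi\ge0$, and $u,u'$ with bounded Laplacian,
\begin{gather}
\|\xi(u)-\xi(u')\|\le d(u,u'),\label{angle}\\
(K+J_\chi)(u)\ge(K+J_\chi)(\vphi)+\int(\tr_\vphi\chi-\underline\chi-s)\,\xi(u)\,dv .\label{sub}
\end{gather}
For smooth potentials, (\ref{angle}) expresses nonpositive curvature (\cite{CaCh}, \cite[III, Section 5]{CC}), and (\ref{sub}) expresses convexity \cite{BB}. The general case follows by smoothing $\vphi$ and the volume forms of $u,u'$.

Given $\vphi_0\in\cH$ and $h>0$, let $\vphi_k$ be the unique minimizer in $\cE^2$ of
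\[
K+\frac1{2h}d(\cdot,\vphi_{k-1})^2,
\]
and set $\vphi^h(t)=\vphi_k$ for $(k-1)h<t\le kh$. The {\it weak Calabi flow} is the $d$-limit $\vphi(t)=\lim_{h\to0}\vphi^h(t)$, see \cite{St}, \cite{BDL}. From now on we work on a fixed bounded time interval, $h$ is small, and constants do not depend on $h$.

\section{Monotonicity formula}

Call a smooth real function $H$ on an open subset of $\mathbb C^n$ {\it 2-positive} if the Hermitian matrix $(\p^I\bar\p^JH)_{|I|,|J|\le2}$ is nonnegative everywhere. Equivalently, at each point these derivatives agree with those of a finite sum $\sum|\sigma|^2$ with $\sigma$ holomorphic. So the property is preserved by coordinate changes, sums, products, and multiplication by the exponential of a pluriharmonic function. If $H>0$, it implies that $\log H$ is plurisubharmonic.

Fix $\Lambda_0\ge1$ such that the matrix of $e^{\Lambda\rho}(\det g)^{-\beta}$ is positive definite for all $\Lambda\ge\Lambda_0$ and $\beta\in[0,1]$. This is possible because, after subtracting a pluriharmonic function from $\rho$ and rescaling by $\Lambda^{-1/2}$, the function converges smoothly to a multiple of $e^{|z|^2}$.

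\begin{defi}
A pair $(a,\Lambda)$, with $a>0$ smooth on $M$ and $\Lambda\ge\Lambda_0$, is admissible if $ae^{(\Lambda-\Lambda_0)\rho}$ is 2-positive in every chart.
\end{defi}

If $\Lambda\ge2\Lambda_0$ and $\theta$ is smooth, then $(1,\Lambda)$ and $(C+\theta,\Lambda)$ are admissible for large $C$. Given an admissible pair and $0<\alpha<\frac1{n+1}$, put
\[
W=ae^{\alpha F-\Lambda\vphi},\qquad E(\vphi)=\int W\,dv,\qquad G=(1+\alpha)\triangle W-\Lambda W .
\]
The gradient of $E$ is $G$. Locally $W=He^\ell$, where
\[
H=ae^{\Lambda\rho}(\det g)^{-\alpha},\qquad \ell=\alpha\log\det g_\vphi-\Lambda(\rho+\vphi),
\]
and $H$ is 2-positive. We regard $e^\ell$ as a Hermitian metric on the trivial line bundle. Its curvature is $\Theta=\Lambda g_\vphi+\alpha Ric$. Write $\sigma_i,\sigma_{ij}$ for covariant derivatives of sections, in a unitary frame of $g_\vphi$. At a point, represent $H$ by $\sum|\sigma|^2$ and set
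\[
Q=\sum|\sigma_{ij}|^2e^\ell\ge0,\qquad N=(\tr\,\Theta)g_\vphi+\Theta-Ric,
\]
\[
Y_j=\sum\sigma_{ij}\overline{\sigma_i}\,e^\ell+N_{j\bar k}W_k+(1-\alpha)RW_j .
\]
Both $Q$ and $Y$ are linear in the derivatives of $H$, and are globally well defined.

\begin{prop}\label{bochner}
For $\vphi\in\cH$,
\begin{equation}\label{identity}
(1-\alpha)R\,\triangle W=-Q+W\langle N,\Theta\rangle+\mathrm{Re}\,\nabla_{\bar j}Y_j .
\end{equation}
Consequently, for $\vphi\in\cH'$, with $c,C>0$ depending only on $n,\alpha,\underline R$,
\begin{equation}\label{mono}
\int sG\,dv\le-c\int(Q+|Ric|^2W)\,dv+C\Lambda^2E .
\end{equation}
\end{prop}

\begin{proof}
Identity (\ref{identity}) involves only $\p^I\bar\p^JH$ with $|I|,|J|\le2$, and is linear in them. So we may take $H=|\sigma|^2$. We have $\sigma_{i\bar j}=-\Theta_{i\bar j}\sigma$. Commuting derivatives and using the Bianchi identity gives
\[
\sigma_{ij\bar j}=\sigma_{i\bar jj}-(\tr\,\Theta)\sigma_i+R_{i\bar k}\sigma_k=-\alpha R_i\sigma-N_{i\bar k}\sigma_k .
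\]
Also $\sigma\overline{\sigma_i}e^\ell=W_{\bar i}$ and $\sigma_k\overline{\sigma_i}e^\ell=W_{k\bar i}+\Theta_{k\bar i}W$. Hence the three terms of $Y$ have divergences
\begin{gather*}
Q-\alpha R_iW_{\bar i}-N_{i\bar k}W_{k\bar i}-W\langle N,\Theta\rangle,\\
(2\alpha-1)R_{\bar k}W_k+N_{j\bar k}W_{k\bar j},\qquad(1-\alpha)(R_{\bar j}W_j+R\triangle W).
\end{gather*}
In the real part of the sum the derivatives of $R$ cancel, and (\ref{identity}) follows. Finally
\[
\langle N,\Theta\rangle=\alpha^2R^2-\alpha(1-\alpha)|Ric|^2+(2(n+1)\alpha-1)\Lambda R+n(n+1)\Lambda^2 .
\]
As $R^2\le n|Ric|^2$, the first two terms add up to at most $-\alpha(1-(n+1)\alpha)|Ric|^2$. Integration and Young's inequality give (\ref{mono}).
\end{proof}

The next proposition rests on the subharmonicity of $\log\det g_\vphi$ along the leaves of a geodesic, which is also behind the convexity of $K$ in \cite{BB}.

\begin{prop}\label{convex}
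For $\vphi,\psi\in\cH'$ we have $E(\psi)\ge E(\vphi)+\int G\,\xi_\vphi(\psi)\,dv_\vphi$.
\end{prop}

\begin{proof}
We may assume that $\vphi,\psi$ are smooth. Join them by Chen's $\eps$-geodesic \cite{Ch00}. This is a smooth path with
\[
c:=\ddot\vphi-|\nabla\dot\vphi|^2=\eps e^{-F},
\]
which converges in $C^1$ to the geodesic. Regard $t$ as $\tau+\bar\tau$ with $\tau$ complex, and let $V=\p_\tau-g_\vphi^{i\bar j}\dot\vphi_{\bar j}\p_i$. For any function $u$ we have $\frac d{dt}\int u\,dv=\int Vu\,dv=\int\bar Vu\,dv$. Direct differentiation gives
\begin{gather*}
V\bar Vu=\p\bar\p u(V,\bar V)-g_\vphi^{i\bar j}c_iu_{\bar j},\qquad\p\bar\p(\rho+\vphi)(V,\bar V)=c,\\
\p\bar\p\log\det g_\vphi\,(V,\bar V)=\triangle c+|\nabla\nabla\dot\vphi|^2 .
\end{gather*}
Since $\log H$ is plurisubharmonic,
\[
\ddot E\ge\int\big(W(\alpha\triangle c-\Lambda c)-\nabla c\cdot\nabla W\big)dv=\eps\int G\,dV .
\]
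Put $\lambda=\log a-\Lambda\vphi$. Admissibility gives $\triangle\lambda\ge-n\Lambda$. Integration by parts with respect to $dv$ yields
\begin{gather*}
\int\triangle W\,dV=\int W(\alpha|\nabla F|^2+\nabla\lambda\cdot\nabla F)\,dV,\\
(1-\alpha)\int W\,\nabla\lambda\cdot\nabla F\,dV=\int W(\triangle\lambda+|\nabla\lambda|^2)\,dV .
\end{gather*}
Hence $\ddot E\ge-C\eps\int W\,dV\ge-C'\eps$, because $\int e^{\alpha F}dV\le1$. Let $\eps\to0$.
\end{proof}

\section{Minimizing movements}
\subsection{Regularity of one step}

\begin{prop}\label{step}
If $\psi\in\cH'$, then the minimizer $\vphi$ of $K+d(\cdot,\psi)^2/2h$ belongs to $\cH'$, and $\xi_\vphi(\psi)=-hs$.
\end{prop}

\begin{proof}
In this proof constants may depend on $\psi$ and $h$. Choose $\tau>0$ with $\chi=Ric(\omega)+\tau\omega>0$. For $\theta\in[0,1]$ consider
\begin{equation}\label{path}
\triangle(F-\tau\vphi)=\theta\big(\tr_\vphi\chi-\underline\chi+\xi_\vphi(\psi)/h\big),\qquad I(\vphi)=I(\psi).
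\end{equation}
The equation says that $s=(1-\theta)(\tr_\vphi\chi-\underline\chi)-\theta\xi_\vphi(\psi)/h$. By (\ref{angle}) and (\ref{sub}), a solution in $\cH'$ minimizes
\[
(1-\theta)(K+J_\chi)+\theta\big(K+d(\cdot,\psi)^2/2h\big).
\]
So it suffices to solve (\ref{path}) for $\theta=1$.

We first bound all solutions. The functional above is at least $\int F\,dv-C$, so $\int F\,dv\le C$. Recall that for some $\eps\in(0,1)$, $\int e^{-2\eps u}dV\le C$ for all potentials $u$ with $\sup u=0$. Jensen's inequality then bounds $\int(\sup\vphi-\vphi)\,dv$. Since $\int\vphi\,dv\le I(\vphi)\le\sup\vphi$, both $|\sup\vphi|$ and $\int|\vphi|\,dv$ are bounded. By (\ref{xi}), $\xi_\vphi(\psi)\ge-C$. Use (C) to solve
\[
dv_u=A^{-1}(1+|F|+|\vphi|)\,dv_\vphi,\qquad\sup u=0,
\]
where $1\le A\le C$. By the arithmetic-geometric mean inequality,
\[
\triangle\big(F-(\tau+1)\vphi+\eps u\big)\ge c(1+|F|+|\vphi|)^{1/n}-C .
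\]
Thus $|F|+|\vphi|\le C$ at a maximum point of $F-(\tau+1)\vphi+\eps u$. It follows that $e^F\le Ce^{-\eps u}$ everywhere. Now (A) bounds $\vphi$, hence also $\xi_\vphi(\psi)$, and (D) bounds $F$ in $W^{2,p}$.

Let $f\in W^{1,p}$, $p>2n$, have mean zero. By (C) there is a unique $\vphi$ with $F-f$ constant and $I(\vphi)=I(\psi)$. For this $\vphi$ the right side of (\ref{path}) has mean zero. Let $S_\theta f\in W^{2,p}$ be the mean zero solution of (\ref{path}), viewed as a linear equation for $F$. The maps $S_\theta$ form a continuous compact homotopy. Their fixed points are bounded, since they give solutions in $\cH'$. Also $S_0f$ is $\tau\vphi$ up to a constant. By the maximum principle, the only fixed point of $\theta'S_0$, $0\le\theta'\le1$, is $0$. The Leray-Schauder theorem gives a fixed point of $S_1$.
\end{proof}

Thus all $\vphi_k$ lie in $\cH'$. Let $s_k=R_{\vphi_k}-\underline R$ and $s_k'=\xi_{\vphi_k}(\vphi_{k+1})/h$, so that $\|s'_k\|=\|s_{k+1}\|$. By (\ref{sub}),
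\[
h\|s_{k+1}\|^2\le K(\vphi_k)-K(\vphi_{k+1})\le h\int s_ks_k'\,dv_{\vphi_k}.
\]
Therefore
\begin{equation}\label{speed}
\|s_k-s_k'\|^2\le\|s_k\|^2-\|s_{k+1}\|^2,\qquad\|s_k\|\le\|s_0\|,\qquad d(\vphi_k,\vphi_l)\le C|k-l|h .
\end{equation}
Propositions \ref{bochner}, \ref{convex} and \ref{step} give, for every admissible pair,
\begin{equation}\label{discrete}
E(\vphi_k)+ch\int(Q+|Ric|^2W)\,dv_{\vphi_k}\le E(\vphi_{k-1})+C\Lambda^2hE(\vphi_k).
\end{equation}

\subsection{Uniform estimates and the chain rule}

Fix a finite atlas of relatively compact charts. In a chart, with $f=\log\det g_\vphi$, set
\[
\Xi=|Ric|^2+|\nabla\nabla f|^2+|\nabla f|^4+|\nabla(\rho+\vphi)|^4+T^2 .
\]

\begin{prop}\label{uniform}
Let $0<\alpha<\frac1{n+1}$.
\begin{enumerate}
\item The potentials $\vphi^h(t)$ are bounded in $C^\gamma$ and their densities are bounded in $L^{1+\alpha}$. They converge in $C^0$ and $L^{1+\alpha}$ respectively, uniformly in $t$, to limits which are continuous in $t$.
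\item Along $\vphi^h$ we have $\iint\Xi e^{\alpha F}dv\,dt\le C$ in each chart, and for every $t_0>0$,
\[
\lim_{\tau\to0}\limsup_{h\to0}\int_{t_0-\tau}^{t_0+\tau}\!\int\Xi e^{\alpha F}dv\,dt=0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
By (\ref{dist}) and (\ref{speed}), $|\sup\vphi_k|\le C$. So (\ref{discrete}) for the pair $(1,2\Lambda_0)$ bounds $e^F$ in $L^{1+\alpha}$, and (A) gives the $C^\gamma$ bound. Multiplying the formula for $\triangle F$ by a truncation of $F$ gives $\int_{|F|\le L}|\nabla F|^2dv\le CL$. Since $|\nabla_0F|^2\le|\nabla F|^2\tr_\omega\omega_\vphi$, each truncation of $F$ is bounded in $W^{1,1}$. As $\alpha$ can be increased, the densities are precompact in $L^{1+\alpha}$. Together with (\ref{speed}), this proves the first statement.

Let $a=1$ and $\Lambda\ge2\Lambda_0$. The matrix of $H$ is positive definite. So $Q$ dominates the contributions of $\sigma=1$ and $\sigma=z_i^2$, in coordinates centered at the given point:
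\[
Q\ge ce^{\alpha F}\big(|\nabla\nabla\ell+\p\ell\otimes\p\ell|^2+T^2\big).
\]
The tensor on the right is a quadratic polynomial in $(\alpha,\Lambda)$. Among its coefficients are $\nabla\nabla f$, $\p f\otimes\p f$ and $\p(\rho+\vphi)\otimes\p(\rho+\vphi)$. They are controlled by its values on any $3\times3$ grid. Use three exponents $\ge\alpha$ where $F\ge0$, and three exponents $\le\alpha$ where $F<0$. This bounds $\Xi e^{\alpha F}$ by a finite sum of integrands from (\ref{discrete}). Sum (\ref{discrete}) over $k$. The second statement follows, since each $E(\vphi^h(t))$ converges uniformly to a continuous function of $t$.
\end{proof}

The next result allows us to compute with $\vphi^h$ as with a smooth flow.

\begin{prop}\label{chain}
Let $0<\alpha<\frac1{2n+2}$. Let $a(x,y,t)$ be any smooth function, evaluated at $y=\vphi^h(x,t)$. As $h\to0$, uniformly in $t_1,t_2$,
\[
\Big[\int ae^{\alpha F}dv\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\Big((a_t+sa_y)e^{\alpha F}+(1+\alpha)R\,\triangle(ae^{\alpha F})\Big)dv\,dt+o(1).
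\]
\end{prop}

\begin{proof}
We have $|\triangle(ae^{\alpha F})|\le C\|a\|_{C^2}(1+\Xi^{1/2})e^{\alpha F}$. By Proposition \ref{uniform} with exponent $2\alpha$, this is bounded in $L^2(dv\,dt)$. So both sides are bounded by $C\|a\|_{C^2}$, and it suffices to treat a dense set of $a$. Linear combinations of the functions $a_1(t)a_2(x)e^{-\Lambda y}$, with $(a_2,\Lambda)$ admissible, are dense. By integration by parts in $t$ we may take $a_1=1$. Then Proposition \ref{convex} gives
\[
h\int s'_{k-1}G_{k-1}\,dv_{\vphi_{k-1}}\le E(\vphi_k)-E(\vphi_{k-1})\le h\int s_kG_k\,dv_{\vphi_k}.
\]
Here $\sum h\|G_k\|^2\le C$, and $\sum h\|s_k-s'_k\|^2\le Ch$ by (\ref{speed}). So the sums of the two outer terms differ by $O(h^{1/2})$.
\end{proof}

\section{H\"older estimate in time}

We need admissible weights adapted to a rough potential. The construction follows Demailly's regularization by Bergman kernels \cite{De}.

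\begin{lem}\label{weight}
Let $\psi$ be $\omega$-plurisubharmonic with $\|\psi\|_{C^\gamma}\le C$. For large $\Lambda$ there is an admissible pair $(a,\Lambda)$ with $\Lambda^{-N}\le ae^{-\Lambda\psi}\le\Lambda^N$. The exponent $N$ and the threshold for $\Lambda$ do not depend on $\psi$.
\end{lem}

\begin{proof}
Take finitely many coordinate balls $B_4^j$, with potentials $\rho_j$, such that the $B_1^j$ cover $M$. Choose $C_0$ with $C_0\rho_j-|z|^2$ plurisubharmonic. Put $m=N_1\log\Lambda$ and $\Lambda'=\Lambda-\Lambda_0-C_0m$. For large $\Lambda$, the function
\[
\Psi_j=(\Lambda-\Lambda_0)\rho_j+\Lambda'\psi-m|z|^2
\]
is plurisubharmonic, with bounded oscillation on balls of radius $\Lambda^{-1/\gamma}$. Let $H_j=\sum|\sigma|^2$, summed over an orthonormal basis of the holomorphic functions in $L^2(B_4^j,e^{-\Psi_j})$.

At $y\in \overline{B_3^j}$, the matrix of $H_j$ lies between $\Lambda^{-N_0}e^{\Psi_j(y)}\Id$ and $\Lambda^{N_0}e^{\Psi_j(y)}\Id$, with $N_0$ independent of $N_1$. The upper bound is Cauchy's estimate on a ball of radius $\Lambda^{-1/\gamma}$. For the lower bound, cut off a polynomial of degree at most two on that ball, and correct it by H\"ormander's theorem with the weight $\Psi_j+2(n+2)\log|z-y|$. The correction preserves the 2-jet at $y$, and costs a fixed power of $\Lambda$.

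Let $\chi_j\geq 0$ equal $1$ on $B_2^j$ and have support in $B_3^j$. Set
\[
a=\sum_j\chi_jH_je^{-(\Lambda-\Lambda_0)\rho_j}.
\]
At $y\in B_1^i$, consider the matrix of $ae^{(\Lambda-\Lambda_0)\rho_i}$ divided by $e^{(\Lambda-\Lambda_0)\rho_i(y)+\Lambda'\psi(y)}$. The $i$-th term is at least $\Lambda^{-N_0}e^{-m}\Id$. The terms with $y\in B_2^j$ are nonnegative. The others are $O(\Lambda^{N_0+4}e^{-4m})$. So the pair is admissible if $3N_1>2N_0+4$. The bounds on $a$ follow from those on $H_j$.
\end{proof}

\begin{prop}\label{holder}
For $b<\frac12$ we have $|\vphi_l-\vphi_k|\le C(|l-k|h)^b$.
\end{prop}

\begin{proof}
We may assume that $\tau=(l-k)h$ is positive and small. Fix $\alpha\in(0,\frac1{n+1})$.

\smallskip\noindent{\bf Lower bound.}
Apply Lemma \ref{weight} with $\psi=\vphi_k$ and $\Lambda=c\tau^{-1/2}$, $c$ small. By (\ref{discrete}), $E(\vphi_l)\le2E(\vphi_k)\le C\Lambda^N$. Thus
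\[
\int_{\{\vphi_l<\vphi_k-\eta\}}e^{(1+\alpha)F_l}dV\le C\Lambda^{2N}e^{-\Lambda\eta}.
\]
Take $\eta=C'\Lambda^{-1}\log\Lambda$ with $C'$ large. Then (\ref{stab}) gives $\vphi_l\ge\vphi_k-2\eta$.

\smallskip\noindent{\bf Upper bound.}
For $k\le j\le l$ and $c\ge0$, let $U_j=U_j^c$ be the largest potential below $\min(\vphi_j,\vphi_k+c)$. Put
\[
y_j(c)=d(\vphi_j,U_j)^2,\qquad m_j(c)=v_{U_j}(\{U_j<\vphi_j\}).
\]
At the base point $\vphi_j$, let $\xi=\xi(U_j)$ and $\xi'=\xi(U_{j-1})$. Since $U_j$ is the projection of $\vphi_j$ to a convex set containing $U_{j-1}$, we have $\|\xi'\|^2\ge\|\xi\|^2+d(U_j,U_{j-1})^2$. By (\ref{angle}) this gives $\langle\xi,\xi'\rangle\ge\|\xi\|^2$. Using (\ref{angle}) again, and then (\ref{sub}),
\[
y_{j-1}\ge\|\xi'+hs_j\|^2\ge2\langle\xi'+hs_j,\xi\rangle-\|\xi\|^2\ge y_j-2h\big(K(U_j)-K(\vphi_j)\big).
\]

By (\ref{env}), the volume forms of $U_j$ and $\vphi_j$ agree on $\{U_j=\vphi_j\}$. Both have mass $m_j$ on the complement, and both densities are bounded in $L^{1+\alpha}$. So $\int u\,dv_u$ differs by $O(m_j)$ at these two potentials. So does $I$, since
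\[
0\le I(\vphi_j)-I(U_j)\le\int(\vphi_j-U_j)\,dv_{U_j}.
\]
Hence the same holds for $J_\omega$. It holds for $J_{-Ric(\omega)}$ too, because $J_\chi+\underline\chi I$ is monotone for $\chi=C\omega\pm Ric(\omega)>0$. For the entropy use $|f\log f|\le Lf+Ce^{-\alpha L/2}(1+f^{1+\alpha})$, where $L\ge1$. We obtain
\[
K(U_j)-K(\vphi_j)\le C(Lm_j+e^{-\alpha L/2}).
\]
The mass $m_j(c+\eta)$ is carried by $\{U_j^{c+\eta}=\vphi_k+c+\eta\}$, where $U_j^{c+\eta}-U_j^c\ge\eta$. By (\ref{dist}), $\eta^2m_j(c+\eta)\le Cy_j(c)$. Since $y_k=0$, the function $y=\max_jy_j$ satisfies
\[
y(c+\eta)\le C\tau\big(L\eta^{-2}y(c)+e^{-\alpha L/2}\big).
\]
Take $\eta=\tau^b$ and $L=\tau^{b-1/2}$. Each step gains a factor $C\tau^{1/2-b}$, up to an exponentially small error. After a bounded number $N'$ of steps, $m_l(N'\eta)\le\tau^{2n}$. By (\ref{stab}), $\vphi_l\le U_l^{N'\eta}+C\tau\le\vphi_k+C\tau^b$.
\end{proof}

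\begin{proof}[Proof of Theorem \ref{apriori}]
Only the last estimate remains. Choose $\Lambda>0$ with $\chi=\Lambda\omega-Ric(\omega)\ge\omega$, and put $f=F+\Lambda\vphi$. Then $R=-\triangle f+n\Lambda-\tr_\vphi\chi$. Integrate against $e^{-f}dv=e^{-\Lambda\vphi}dV$. Since $\int e^{-f}\triangle f\,dv\ge0$, we get
\[
\int s_ke^{-\Lambda\vphi_k}dV\le C-c\int T_k\,dV .
\]
By (\ref{xi}), $\delta_k=\vphi_k-\vphi_{k-1}\le hs_k$. Taylor's formula then gives
\[
ch\int T_k\,dV\le Ch+\frac1\Lambda\int(e^{-\Lambda\vphi_k}-e^{-\Lambda\vphi_{k-1}})\,dV+C\int\delta_k^2\,dV .
\]
By Proposition \ref{holder}, $\delta_k^2\le Ch^{1-1/n}$. On the set where $T_k\ge C_1h^{-1/n}$, with $C_1$ large, the last term is absorbed by the left side. Elsewhere $e^{-F}\le T^n\le Ch^{-1}$, so the contribution is at most $Ch^{-1}\int\delta_k^2\,dv\le Ch$. Summing over $k$ gives $\iint T\,dV\,dt\le C$. Conclude by $e^{-F/n}\le T$ and Fatou's lemma.
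\end{proof}

\section{$\eps$-regularity theorem}

A {\it frame} consists of a center $(z_0,t_0)$ in a chart, a radius $r$, an invertible matrix $A$, and a pluriharmonic polynomial $q$ of degree at most two. It defines
\[
\Phi^h(z,t)=r^{-2}(\rho+\vphi^h-q)(z_0+rAz,\,t_0+r^4t),\qquad\Phi=\lim_{h\to0}\Phi^h .
\]
We require these to be defined near the closure of $Q_1$, where $Q_\varrho=B_\varrho\times(-\varrho^4,\varrho^4)$. In a frame, all quantities refer to $g=(\Phi^h_{i\bar j})$ and to the Euclidean background:
\[
F=\log\det g,\quad dv=e^Fdx,\quad T=\tr\,g^{-1},\quad R=-\triangle F,\quad\kappa=r^2\underline R .
\]
Proposition \ref{chain} holds in the frame, with $s=R-\kappa$, for $a$ of compact support in $z$. Fix $0<\alpha_1<\alpha_2<\frac1{2n+2}$. For $\alpha\in\{\alpha_1,\alpha_2\}$ put
\begin{gather*}
w=\Phi^h-|z|^2,\qquad P=g^{-1}-\Id,\qquad m=\min(1,|P|),\\
d\mu=e^{\alpha F}dv,\qquad D=\nabla\nabla F+\alpha\,\p F\otimes\p F .
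\end{gather*}
Here $|P|$ is the Hilbert-Schmidt norm, which equals $|\p\bar\p w|_g$. The {\it excess} is
\begin{gather*}
X(t)=\kappa^2+\int_{B_1}(w^2+m^2)\,dx+\sum_\alpha\int_{B_1}\big(|Ric|^2+|D|^2+(1+T)|\nabla F|^2+|P|^2\big)d\mu,\\
\cX=\limsup_{h\to0}\int_{-1}^1X(t)\,dt .
\end{gather*}
The limit may be taken along any fixed sequence of $h$.

\begin{theo}\label{epsreg}
There is $\eps_0=\eps_0(n)>0$ with the following property. If $\cX+\sup_{Q_1}|\Phi-|z|^2|\le\eps_0$ in some frame, then near its center $\vphi$ is smooth, $\omega_\vphi>0$, and (\ref{flow}) holds.
\end{theo}

\subsection{Estimates at a fixed time}

We use freely that $\triangle w=n-T=-\tr P$, that $1+T$ is comparable to $1+|P|$, and that $|\nabla\theta|^2\le CT$ and $|\triangle\theta-\triangle_0\theta|\le C|P|$ for a fixed smooth $\theta$. Where $|P|\le\frac12$, the metric is equivalent to $\Id$ and $F=\triangle w+O(|P|^2)$. Separating this set from its complement, we get
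\begin{equation}\label{point}
|d\mu-dx|\le Cm(d\mu+dx),\quad d\mu-dx=\big((1+\alpha)\triangle w+O(|P|^2)\big)d\mu+O(m^2)dx .
\end{equation}
Fix $\beta\in C_c^\infty(\mathbb R)$ with $\beta(y)=y$ for $|y|\le n$. In the same way,
\begin{equation}\label{beta}
e^{-\alpha F}\beta(F)=O(m),\quad e^{-\alpha F}\beta(F)=\triangle w+O(|P|^2),\quad e^{-\alpha F}\beta'(F)=1+O(m).
\end{equation}

If $|u|\le\delta$ and $Z$ has compact support, we have the Hardy inequality
\begin{equation}\label{hardy}
\int\Big(\frac{(\triangle u)_+}\delta+\frac{|\nabla u|^2}{\delta^2}\Big)Z^2dv\le C\int\Big(|\nabla Z|^2+\frac{(\triangle u)_-}\delta Z^2\Big)dv,
\end{equation}
with an absolute constant. To see it, integrate $Z^2\triangle e^{u/\delta}$ by parts and use the Cauchy-Schwarz inequality.

For a ball $B'\Subset B_1$ and a cutoff function $\eta\in C_c^\infty(B_1)$, define
\begin{gather*}
L=\int_{B'}m^2dx+\sum_\alpha\int_{B'}\big(|P|^2+w^2+(1+T)|\nabla w|^2+(1+T+|\nabla w|^2)|\nabla F|^2\big)d\mu,\\
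Z_0=\eta e^{\alpha F/2},\quad Z_1=Z_0|\nabla F|,\quad Z_2=Z_0\big(|P|^{1/2}-\tfrac14\big)_+,\quad Z_3=Z_0\big(\sqrt T-\sqrt{2n}\big)_+ .
\end{gather*}
Write $|\nabla dz|^2=\sum_i|\nabla dz_i|^2$. Constants may depend on $B'$ and on the test functions.

\begin{lem}\label{static}
If $|w|\le\delta\le1$ on $B_1$, then
\begin{gather}
\int_{B'}|\nabla dz|^2d\mu+\sum_{i=1}^3\int(|\nabla Z_i|^2+Z_i^2)\,dv+L\le CX,\label{crude}\\
\int_{B'\cap\{T\ge4n\}}T^2d\mu\le C\delta X .\label{tail}
\end{gather}
\end{lem}

\begin{proof}
The Bochner formula for the holomorphic forms $dz_i$ reads $\triangle T=|\nabla dz|^2+R-\langle Ric,\p\bar\p w\rangle$. Hence
\[
\triangle(T+F)=|\nabla dz|^2+O(|Ric||P|).
\]
The entries of $P$ have gradients at most $CT^{1/2}|\nabla dz|$. As a function of $P$, $T+F$ has a critical point at $0$. Thus $|\nabla(T+F)|$ is at most $C|P||\nabla dz|$ where $|P|\le\frac12$, and at most $CT^{1/2}|\nabla dz|+|\nabla F|$ everywhere. Multiply the equation by $\eta^2e^{\alpha F}$ and integrate by parts. Young's inequality gives $\int\eta^2|\nabla dz|^2d\mu\le CX$.

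The bounds for $Z_2,Z_3$ follow, since $1+T\le C|P|$ on their supports. Up to a constant, $e^{\alpha F/2}|\nabla F|$ is the norm of the covariant derivative of the section $1$ in the metric $e^{\alpha F}$. By Kato's inequality its gradient is at most $C(|D|+|Ric|)e^{\alpha F/2}$. This gives the bound for $Z_1$.

Next, integration by parts gives
\begin{equation}\label{gradw}
\begin{split}
\int\eta^2|\nabla w|^2d\mu&\le C\int_{B_1}\big(|w||P|+w^2+\delta^2|\nabla F|^2\big)d\mu,\\
\int_{B_1}w^2d\mu&\le C\int_{B_1}w^2dx+C\delta^2X ,
\end{split}
\end{equation}
where the second line comes from separating $\{|P|\le\frac12\}$. Apply (\ref{hardy}) with $u=-w$, with $1$ in place of $\delta$, and with $Z=Z_1,Z_2$. This bounds the integrals of $|\nabla w|^2|\nabla F|^2$ and of $|P||\nabla w|^21_{\{|P|\ge1/4\}}$. So $L\le CX$. Finally, (\ref{tail}) is (\ref{hardy}) with $u=-w$ and $Z=Z_3$.
\end{proof}

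\begin{lem}\label{formulas}
Let $|w|\le1$ and $\theta,\theta_1,\theta_2\in C_c^\infty(B')$. Then
\begin{gather}
\int\theta\triangle w\,d\mu=\int w\triangle_0\theta\,d\mu+O(L),\label{f1}\\
\int\theta R\,d\mu=-\int w\triangle_0^2\theta\,dx+O(X).\label{f2}
\end{gather}
For $a=\theta_1+\theta_2w$, the time derivative of $\int a\,d\mu$, in the sense of Proposition \ref{chain}, is
\begin{equation}\label{f3}
-\int a\cQ\,d\mu+\int\Big(R\big((1+\alpha)\triangle_0\theta_1+\theta_2\big)-\kappa\theta_2\Big)d\mu+O\big((XL)^{1/2}\big),
\end{equation}
where $\cQ$ is comparable to $|D|^2+|Ric|^2$.
\end{lem}

\begin{proof}
Two integrations by parts give
\[
\int\theta\triangle w\,d\mu=\int w\triangle\theta\,d\mu+\alpha\int(w\nabla\theta-\theta\nabla w)\cdot\nabla F\,d\mu,
\]
and (\ref{f1}) follows. By (\ref{beta}), modulo $O(X)$ we have
\[
\int\theta R\,d\mu\equiv\int\nabla\theta\cdot\nabla F\,d\mu\equiv-\int\beta(F)\triangle\theta\,dv\equiv-\int\triangle_0\theta\,\triangle w\,d\mu .
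\]
Now (\ref{f1}) and (\ref{point}) give (\ref{f2}).

For (\ref{f3}), let $W=e^{\alpha F}$ and expand $\triangle(aW)=a\triangle W+2\nabla a\cdot\nabla W+W\triangle a$. The local identity (\ref{identity}), with $H=1$ and $\Lambda=0$, applies to the first term. It gives
\[
\cQ=\frac{1+\alpha}{1-\alpha}\big(\alpha^2|D|^2+\alpha(1-\alpha)|Ric|^2-\alpha^2R^2\big),\qquad|Y|\le CW|\nabla F|(|D|+|Ric|).
\]
The remaining error is at most
\[
C\int(|D|+|Ric|)\big(|\nabla a||\nabla F|+|\triangle a-\triangle_0\theta_1|\big)d\mu .
\]
Here $|\nabla a|\le C(T^{1/2}+|\nabla w|)$ and $|\triangle a-\triangle_0\theta_1|\le C(|P|+|w|+T^{1/2}|\nabla w|)$. So the error is $O((XL)^{1/2})$.
\end{proof}

\subsection{Decay of the excess}

Call a frame {\it flat} if $|\Phi-|z|^2|\le2^{-9}$ on $Q_1$.

\begin{prop}\label{decay}
There are $\eps_1,\vartheta\in(0,\frac14)$ and $C$, depending only on $n$, with the following property. Suppose that a flat frame has $\cX\le\eps^2$, with $0<\eps\le\eps_1$. Then there is a flat frame with the same center, with $\vartheta$ times the radius, and with $\cX\le\vartheta\eps^2$. Its matrix and polynomial, expressed in the old frame, are within $C\eps$ of $\Id$ and $0$.
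\end{prop}

\begin{proof}
Take any sequence of flat frames with $\cX\le\eps^2$, $\eps=\eps_j\to0$. It suffices to verify the conclusion along a subsequence, with universal $\vartheta$ and $C$. The statements below hold whenever $h=h_j$ tends to $0$ fast enough. In particular $|w|\le2^{-8}$, $w=\Phi-|z|^2+o(\eps)$, $\int X\,dt\le2\eps^2$, and the errors in Proposition \ref{chain} are $o(\eps^2)$.

\begin{claim}\label{c1}
Uniformly in $t$, on $B_{7/8}$, we have $e^F\to1$ in $L^{1+\alpha_2}$, $P\to0$ in measure, and $w\to0$ uniformly.
\end{claim}

\begin{proof}
We have $\mu(B_1)\le C(1+X)$. So both (\ref{f3}) and $\int a\,d\mu-\int\theta_1dx$ are $O(X^{1/2}+X)$, and their time integrals tend to zero. Hence $d\mu\to dx$ and $w\,d\mu\to0$ weakly in $B_1$, uniformly in $t$, for both exponents.

Put $y=e^{(1+\alpha_1)F}$ and $p=(1+\alpha_2)/(1+\alpha_1)$. The nonnegative function $y^p-1-p(y-1)$ tends to $0$ in $L^1_{loc}$. Therefore $e^F\to1$ in $L_{loc}^{1+\alpha_2}$, and $w\to0$ weakly. Then the nonnegative function $\tr\,g-ne^{F/n}$ also tends to $0$ in $L^1_{loc}$, so $g\to\Id$ in measure. By plurisubharmonicity, $w\to0$ in $L^1_{loc}$ and $w\le o(1)$ on $B_{7/8}$.

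For $z_1\in B_{7/8}$ and $c>0$, the pluriharmonic function $u=|z|^2-|z-z_1|^2-c$ lies below $\Phi^h$ on $\p B_{1/16}(z_1)$. On this ball, solve $\det\psi_{i\bar j}=e^F1_{\{\Phi^h<u\}}$ by (B). Then $\psi\to0$ uniformly, and the comparison principle gives $u+\psi\le\Phi^h$. Hence $w(z_1)\ge-c-o(1)$.
\end{proof}

Pass to a subsequence such that $(\Phi-|z|^2)/\eps\to w_\infty$ weakly in $L^2(Q_1)$ and $\kappa/\eps\to\kappa_\infty$. Let $\zeta$ be a smooth cutoff function of $|P|$, equal to $1$ for $|P|\le\frac14$ and to $0$ for $|P|\ge\frac12$.

\begin{claim}\label{c2}
On $Q_{3/4}$ we have $\p_tw_\infty=-\triangle_0^2w_\infty-\kappa_\infty$, and $w/\eps\to w_\infty$ strongly in $L^2$.
\end{claim}

\begin{proof}
By (\ref{f2}) and (\ref{f3}), the derivative of $\int\theta w\,d\mu$ is
\[
-\int w\triangle_0^2\theta\,dx-\kappa\int\theta\,dx+O(X).
\]
Also, for $\theta$ supported in $B_{7/8}$, Claim \ref{c1} gives
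\[
\Big|\int\theta w\,d\mu-\int\theta\zeta w\,dx\Big|\le C\int_{B_{7/8}}|w|\,m\,(d\mu+dx)=o(1)X^{1/2}.
\]
So $t\mapsto\eps^{-1}\int\theta\zeta w\,dx$ is $o(1)$-close in $L^2$ to a bounded sequence in $BV$. By (\ref{crude}), $\zeta w/\eps$ is bounded in $L^2_tW^{1,2}(B_{7/8})$. These two facts make it precompact in $L^2(Q_{3/4})$. Finally
\[
\iint_{Q_{3/4}}(1-\zeta)^2w^2dx\,dt\le C\sup_{Q_{3/4}}w^2\iint m^2dx\,dt=o(\eps^2).
\]
This proves strong convergence, and the equation follows by passing to the limit.
\end{proof}

Let $X_0=\kappa^2+\int_{B_1}w^2dx$, and let $X_{1/2}$ be $X$ with $B_{1/2}$ in place of $B_1$.

\begin{claim}\label{c3}
For each $\lambda>0$ there is $C_\lambda$ such that, for every sequence of flat frames with $\cX=O(\eps^2)$,
\[
\int_{-1/16}^{1/16}X_{1/2}\,dt\le\lambda\int_{-1}^1X\,dt+C_\lambda\int_{-1}^1X_0\,dt+o(\eps^2).
\]
\end{claim}

\begin{proof}
Claim \ref{c1} applies to such a sequence. By that claim and (B), at each time there is a smooth plurisubharmonic $\psi$ on $B_{7/8}$ with $\det\psi_{i\bar j}\ge e^Fm^n$ and $\sup|\psi|=o(1)$. Then $\triangle\psi\ge nm$. The eigenvalues of $P$ are at least $-m$, so
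\[
\triangle(2\psi-w)\ge2nm+\tr P\ge|P| .
\]
Apply (\ref{hardy}) to $2\psi-w$ and to $\psi$. For $Z$ supported in $B_{7/8}$ we obtain, uniformly in $t$,
\begin{equation}\label{fine}
\int(|P|+|\nabla w|^2)Z^2dv\le o(1)\int|\nabla Z|^2dv .
\end{equation}

Call a function of $t$ {\it negligible} if, for every $\lambda>0$, its absolute value is at most $(\lambda+o(1))X+C_\lambda X_0$. If $f\geq0$ is negligible, so is $(fX)^{1/2}$. We show that $L$ is negligible for $B'=B_{3/4}$, shrinking the ball slightly at each of the following steps.

By (\ref{fine}) for $Z_1$ and $Z_2$,
\begin{equation}\label{bad}
\int(|P|+|\nabla w|^2)|\nabla F|^2d\mu+\int_{\{|P|\ge1/4\}}|P|(|P|+|\nabla w|^2)\,d\mu=o(1)X .
\end{equation}
Together with (\ref{gradw}), applied inside $B_{7/8}$, this shows that $\int(w^2+(1+T)|\nabla w|^2)d\mu$ is negligible. Integrate $\eta^2e^{\alpha F}w_{i\bar j}w_{j\bar i}$ by parts, using $\triangle w=n-T$. We get
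\[
\int\eta^2|P|^2d\mu\le C\int\eta|\nabla w|\big(T^{1/2}|\nabla dz|+T^{1/2}|P|+|P||\nabla F|\big)d\mu,
\]
which is negligible by (\ref{crude}) and the preceding bounds. Next,
\[
\int\eta^2\beta'(F)|\nabla F|^2dv=\int\beta(F)(\eta^2R-2\eta\nabla\eta\cdot\nabla F)\,dv .
\]
The right side is at most $C(X\int_{\mathrm{supp}\,\eta}|P|^2d\mu)^{1/2}$. By (\ref{beta}) and (\ref{bad}), $\int(1+T)|\nabla F|^2d\mu$ is negligible. Lastly, $\eta(1-\zeta)$ has Euclidean Dirichlet integral at most $CX$, and vanishes outside a set of measure $o(1)$. The Sobolev inequality gives $|\{|P|\ge\frac12\}|=o(1)X$. So $\int m^2dx$ is negligible, and hence so is $L$.

Now take $\eta\ge0$ supported in $B_{3/4}$ and equal to $1$ on $B_{1/2}$. Set
\[
a=\eta-(1+\alpha)w\triangle_0\eta .
\]
This choice cancels the linear terms twice. First, by (\ref{point}) and (\ref{f1}), $\int a\,d\mu-\int\eta\,dx=O(L)$. Second, the term linear in $R$ vanishes in (\ref{f3}). The term with $\kappa$ is $O((XX_0)^{1/2})$, by (\ref{point}) and $\int\triangle_0\eta\,dx=0$. So the derivative of $\int a\,d\mu$ is $-\int\eta\cQ\,d\mu$ plus a negligible function. Integrate against a cutoff function of $t$. This gives the asserted bound for $|D|^2+|Ric|^2$. The other terms of $X_{1/2}$ are at most $L+X_0$.
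\end{proof}

By Claim \ref{c2}, $w_\infty$ is smooth with universal interior bounds. Let $p(z)$ be its Taylor polynomial of degree two in $z$ at the origin, so that $|w_\infty-p|\le C(|z|^3+|t|)$. Write
\[
|z|^2+\eps p=|A^{-1}z|^2+q
\]
with $q$ pluriharmonic and $|A-\Id|\le C\eps$. Consider the frames with these $A,q$ and relative radius $2^{-i}$, $i\ge1$. By Claim \ref{c1}, each of them is flat for large $j$. Let $x_i=\limsup_j\eps^{-2}\int X\,dt$ in the $i$-th frame. Then $x_1\le C$. By Claim \ref{c2}, $\limsup_j\eps^{-2}\int X_0\,dt\le C4^{-i}$ in that frame. Scaling and Claim \ref{c3} give
\[
x_{i+1}\le2^{2n+8}(\lambda x_i+CC_\lambda4^{-i}).
\]
With $\lambda=2^{-2n-11}$, it follows that $x_i\le C4^{-i}$ for a universal $C$. Choose $\vartheta=2^{-i}<\frac14$ with $C\vartheta<\frac12$. These frames do not depend on $h_j$. So $h_j$ can be chosen to nearly realize $\cX$ in the last one, and the proposition follows.
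\end{proof}

\subsection{Smoothness}

\begin{proof}[Proof of Theorem \ref{epsreg}]
Every point of $Q_{1/2}$ is the center of a flat frame of relative radius $\frac14$ with $\cX\le C\eps_0$. Iterate Proposition \ref{decay}. The changes of the matrices are summable. So at each center there is a quadratic polynomial $p(z)$ such that the mean of $|\Phi-p|^2$ over the cylinder of radius $\varrho$ is at most $C\eps_0\varrho^5$. By Campanato's theorem, $\nabla_0^2\Phi$ is H\"older continuous, with exponent $\frac12$ in $z$ and $\frac18$ in $t$. Also $g_\infty=(\Phi_{i\bar j})$ is close to $\Id$.

All further statements are local in $Q_{1/2}$. Cover by cylinders of radius $\varrho$, use the decay of the excess on each, and let $\varrho\to0$. This gives
\begin{equation}\label{strong}
\iint|g^{-1}-g_\infty^{-1}|^2d\mu\,dt\to0,\qquad g\to g_\infty\ \text{in measure},\qquad\text{as }h\to0 .
\end{equation}
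By (\ref{crude}), $\zeta P$ is bounded in $L_t^2W^{1,2}$, so $g_\infty\in L_t^2W^{1,2}$.

Let $F_\infty=\log\det g_\infty$. By (\ref{speed}), along a subsequence $Re^{F/2}$ has a weak $L^2$ limit, which we write as $R_\infty e^{F_\infty/2}$. By (\ref{strong}) and Proposition \ref{uniform}, we can pass to the limit in $\iint\theta R\,dv\,dt=-\iint F\triangle\theta\,dv\,dt$. Thus $\triangle_{g_\infty}F_\infty=-R_\infty$ weakly. The coefficients are continuous, so $F_\infty\in L_t^2W^{2,2}$. Since $F_\infty$ is bounded, $\nabla_0F_\infty\in L^4$. Difference quotients of $\log\det\Phi_{i\bar j}=F_\infty$ give first $\nabla_0^3\Phi\in L^4$, and then $\nabla_0^4\Phi\in L^2$.

We next identify $\Phi_t$, which lies in $L^2$ by (\ref{dist}) and (\ref{speed}). Let $\Psi$ be a mollification of $\Phi$ in space and time, and let $u=\Phi^h-\Psi$. For a test function $\theta(z,t)$, Proposition \ref{chain} with $a=\theta u$ gives
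\[
\iint\big(\theta_tu+\theta(R-\kappa-\Psi_t)\big)d\mu\,dt=-(1+\alpha)\iint R\,\triangle(\theta ue^{\alpha F})\,dv\,dt+o(1).
\]
The last integral is bounded by
\[
C\iint|R|\Big(|\triangle u|+|\nabla u|(T+|\nabla F|^2)^{1/2}+|u|(T+|R|+|\nabla F|^2)\Big)d\mu\,dt .
\]
Let $h\to0$ and then $\Psi\to\Phi$. The first term tends to $0$ by (\ref{strong}), and the third by Proposition \ref{uniform}. For the second, note that $\triangle(-u)\ge-n$. So (\ref{hardy}) gives
\[
\int|\nabla u|^2Z_i^2\,dv\le C\sup|u|\,(1+X),\qquad i=0,1,2,
\]
and this term tends to $0$ as well. Therefore $\Phi_t=R_\infty-\kappa$, that is,
\[
\Phi_t+g_\infty^{i\bar j}g_\infty^{k\bar l}\Phi_{i\bar jk\bar l}=g_\infty^{i\bar j}g_\infty^{k\bar q}g_\infty^{p\bar l}\Phi_{p\bar qi}\Phi_{k\bar l\bar j}-\kappa .
\]
Since $\nabla_0^2\Phi$ is $C^{1/2}$ in $z$, the Gagliardo-Nirenberg inequality shows that $\nabla_0^4\Phi\in L^p$ implies $\nabla_0^3\Phi\in L^{3p}$. Interior parabolic $L^p$ theory then gives $\nabla_0^4\Phi,\Phi_t\in L^{3p/2}$. Starting from $p=2$, we reach every $p$. Schauder theory now shows that $\Phi$ is smooth.
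\end{proof}

\section{Partial regularity}

Fix any $t_0>0$. We verify the hypothesis of Theorem \ref{epsreg} at $(x,t_0)$ for almost every $x$ with $e^{F(x,t_0)}>0$. The main point is uniform closeness to a quadratic polynomial, since a plurisubharmonic function can dip on very thin sets. We obtain it from closeness in the mean at a polynomial rate.

\begin{lem}\label{taylor}
For almost every such $x$, in a chart, there are $c,C>0$ and a quadratic polynomial $p$ with positive Levi form such that, for small $r$,
\[
\int_{B_r(x)}|\rho+\vphi(t_0)-p|\,dx\le Cr^{2n+2+\gamma/2},\qquad|B_r(x)\cap\{e^{F(t_0)}<c\}|\le Cr^{2n+2}.
\]
\end{lem}

\begin{proof}
Consider $\vphi^h(t_0)$. The integrals of $|Ric|^2$ and $R^2$ differ by a cohomological constant, so $\|Ric\|\le C$. Let $\Gamma$ be the Hessian of the identity map $(M,\omega_\vphi)\to(M,\omega)$. For large $A$, the Chern-Lu inequalities give
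\[
\triangle(\log T-A\vphi)\ge T-|Ric|-An,\qquad\triangle T\ge|\Gamma|^2-C(T^2+|Ric|^2).
\]
Integrate the first against $Te^{-A\vphi}dv$ to get $\|T\|\le C$. The second then gives $\|\Gamma\|\le C$.

Let $g^h$ be the matrix of the metric in the chart. We have shown that $\zeta(g^h)$ is bounded in $W^{1,2}$ for every smooth $\zeta$ of compact support in the cone of positive matrices. So a subsequence of $g^h$ converges almost everywhere, in the one point compactification of this cone, to some $g$, and $\zeta(g)\in W^{1,2}$. The densities converge, and $\tr\,g^h$ is bounded in $L^1$. Hence $g$ is a positive matrix at almost every point where $e^{F(t_0)}>0$. Wherever $g$ is a matrix, $\det g$ gives the limit density.

Choose $0\le\zeta\le1$ from a fixed countable family, with $\zeta=1$ near $g(x)$. Put $u=\zeta(g)$, $U=ug$ and $\Phi=\rho+\vphi(t_0)$. Gradients of uniformly convergent subharmonic functions converge in $L^2_{loc}$. So we obtain in the limit
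\begin{equation}\label{weakid}
(\Phi_{i\bar j})\ge U,\qquad\int\theta\,U_{i\bar j}\,dx=-\int\Phi_i(\theta u)_{\bar j}\,dx .
\end{equation}
Normalize so that $x=0$ and $g(x)=\Id$. For almost every $x$, the functions $u,U$ are differentiable in $L^2$ at $x$, and $x$ is a Lebesgue point of $|\nabla_0u|^2$. Since $\triangle_0\Phi$ is a measure, we may also assume that $\Phi$ has a second order Taylor polynomial $p$ in the $L^1$ sense \cite{CZ}.

Dilate $B_r$ to $B_1$, and let $w(z)=r^{-2}(\Phi-p_1)(rz)-|z|^2$, where $p_1$ is the affine part of $p$. On $B_4$ we have
\[
\|u-1\|_{L^2}+\|U-\Id\|_{L^2}+\|\nabla_0u\|_{L^2}\le Cr,\quad\|w\|_{L^1}\le C,\quad\sup|w|\le Cr^{\gamma-2}.
\]
The first bound proves the assertion about $\{e^F<c\}$. As $\triangle_0w\ge-n$, the other two give $\int_{B_2}|\nabla_0w|^2\le Cr^{\gamma-2}$. For $\theta\in C_c^\infty(B_2)$, (\ref{weakid}) yields
\[
\langle\triangle_0w,\theta\rangle=\int\big(\theta\,\tr(U-u\,\Id)+\theta w_iu_{\bar i}-(1-u)w_i\theta_{\bar i}\big)dx=O(r^{\gamma/2}).
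\]
By the inequality in (\ref{weakid}), the negative part of $\triangle_0w$ has mass $O(r)$. Hence $|\triangle_0\Phi-n|(B_r)\le Cr^{2n+\gamma/2}$ for all small $r$. The pointwise Schauder estimate for the Laplacian, in $L^1$ mean, gives the stated rate for $\Phi-p$. The Levi form of $p$ is at least $\Id$, by (\ref{weakid}).
\end{proof}

Use the frames centered at $(x,t_0)$, with dyadic radius $r$, in which $p$ becomes $|z|^2$.

\begin{lem}\label{sup}
For almost every such $x$, $\sup_{Q_2}|\Phi-|z|^2|\le r^{\gamma'}$ for some $\gamma'>0$ and all small dyadic $r$.
\end{lem}

\begin{proof}
Let $t_i=t_0+ir^5$, with $|t_i-t_0|\le17r^4$. By (\ref{dist}) and (\ref{speed}),
\[
\int\sum_i(\vphi(t_i)-\vphi(t_0))^2dv_{\vphi(t_0)}\le Cr^7 .
\]
Apply Fubini's theorem and the Borel-Cantelli lemma. For almost every $x$ and each integer $k$, the same integral over $B_{kr}(x)$ is at most $r^{2n+6}$ for all small dyadic $r$. Let $w$ be $\Phi-|z|^2$ at one of these times, and put $\eps=r^{\gamma/4}$. By Lemma \ref{taylor}, $|w|\le\eps$ on $B_4$ outside a set of measure $C\eps$. Also $\|w\|_{C^\gamma}\le Cr^{-2}$.

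Let $\sigma=\eps^{1/4n}$. For each $y$, the function $w+|z-y|^2$ is plurisubharmonic. The mean value inequality gives
\[
w(y)\le C\sigma^2+C\eps^{1/2}\sup_{B_\sigma(y)}w_+ .
\]
A bounded number of iterations yields $w\le C\sigma^2$ on $B_3$. For $y\in B_2$, the function $S(\varrho)=\sup_{B_\varrho(y)}(w+|z-y|^2)$ is convex in $\log\varrho$. It satisfies $S(2\sigma)\le C\sigma^2$ and $S(\sigma)\ge-\eps$. Thus $S(r^{3/\gamma})\ge-C\sigma^2|\log r|$, and the H\"older bound gives $w(y)\ge-C\sigma^2|\log r|-Cr$.

Between consecutive times $t_i$, $\Phi$ varies by at most $Cr^{1/4}$. This is Proposition \ref{holder} with $b=9/20$, and it completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Sigma$ be the complement of the largest open set on which $\vphi$ is a smooth solution of (\ref{flow}) with $\omega_\vphi>0$. Fix $\alpha_3\in(\alpha_2,\frac1{n+1})$. By Proposition \ref{uniform}, there are $\eta_r\to0$ such that the measures
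\[
\int_{|t-t_0|\le16r^4}\Big(r^{-4}e^{\alpha_3F}+\eta_r^{-1}\Xi\,(e^{\alpha_1F}+e^{\alpha_2F})\Big)dv\,dt
\]
on the chart have mass at most $C$ as $h\to0$. Pass to a sequence of $h$ along which they converge weakly, for each dyadic $r$, to measures $\nu_r$. By Fatou's lemma, $\liminf_rr^{-2n}\nu_r(B_{kr}(x))<\infty$ for almost every $x$ and every $k$.

Take such an $x$ at which Lemma \ref{sup} also holds. Then along a sequence $r\to0$, with $h$ small enough depending on $r$, we have in the frame $|w|\le2r^{\gamma'}$ on $Q_2$, and
\begin{gather*}
\iint_{Q_2}e^{\alpha_3F}dv\,dt\le C,\qquad\iint_{Q_2}T^2d\mu\,dt\le Cr^{-4},\\
\iint_{Q_2}\big(|Ric|^2+|\nabla\nabla F|^2+|\nabla F|^4\big)d\mu\,dt\to0 .
\end{gather*}
For fixed radii $\varrho<\varrho'\le2$, estimate (\ref{tail}) gives
\[
\sum_\alpha\iint_{Q_\varrho\cap\{T\ge4n\}}T^2d\mu\,dt\le Cr^{\gamma'}\Big(1+\sum_\alpha\iint_{Q_{\varrho'}}T^2d\mu\,dt\Big).
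\]
Iterate this a bounded number of times. We find that $\iint_{Q_1}T^2d\mu\,dt$ is bounded, and that its part over $\{T\ge4n\}$ tends to zero. In particular $\iint_{Q_1}(1+T)|\nabla F|^2d\mu\,dt\to0$.

Since $|\nabla_0F|^2\le|\nabla F|^2\tr\,g$, the Euclidean gradient of each truncation of $F$ tends to zero in $L^1(Q_{3/2})$. The densities $e^F$ are uniformly integrable. So they are asymptotic in $L^1$ to functions of $t$ alone. On the other hand, $w\to0$ uniformly, so $e^Fdx\to dx$ weakly, uniformly in $t$. Hence $e^F\to1$ in $L^1$. As in Claim \ref{c1}, $P\to0$ in measure. With the bounds on $T$ and $e^F$, this gives
\[
\iint_{Q_1}\big(|P|^2d\mu+m^2dx\big)dt\to0 .
\]
Also $\kappa\to0$. Thus $\cX\to0$, and Theorem \ref{epsreg} shows that $(x,t_0)\notin\Sigma$.

We have proved that $e^{F(t_0)}=0$ almost everywhere on $\Sigma_{t_0}$, for every $t_0>0$. This is the statement about volume. By Theorem \ref{apriori}, $e^F>0$ almost everywhere in $M\times(0,\infty)$. So $\Sigma$ has measure zero.
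\end{proof}

\end{document}
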